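\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\tr}{\operatorname{tr}}

\title{Theta series and the non-existence of fake real Grassmannians of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge q\ge 3$ be odd. We prove that, if $p+q$ exceeds an absolute constant, every cocompact lattice in $O(p,q)$ has a cohomology class which does not come from an invariant form. There is no restriction on the number field, the level or the real rank, and no finite cover is taken. Consequently, no compact locally symmetric manifold of this type has the Betti numbers of its compact dual. The Euler characteristic vanishes here, so the volume method used for fake projective spaces is not available.
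\end{abstract}

\section*{Introduction}

This paper deals with the existence problem for compact locally symmetric manifolds whose cohomology is as small as possible.

Let $X$ be a symmetric space of non-compact type and let $X_u$ be its simply connected compact dual. Let $\Gamma$ be a torsion-free cocompact lattice in the identity component of the isometry group of $X$. The invariant differential forms give an injection $H^*(X_u,\mathbb{C})\rightarrow H^*(\Gamma\backslash X,\mathbb{C})$.

\begin{df}
If this injection is bijective, that is, if $\Gamma\backslash X$ and $X_u$ have the same Betti numbers, then $\Gamma\backslash X$ is called a fake $X_u$.
\end{df}

The best known examples are the fake projective planes, classified by Prasad-Yeung \cite{PY1} and Cartwright-Steger \cite{CS}. Other Hermitian spaces are treated in \cite{PY2}, and arithmetic fake spheres of even dimension by Emery \cite{E}. The existence problem for a general $X_u$ is formulated in \cite{E} Section 1.3.

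All of these works use the Euler characteristic. If $\chi(X_u)\neq 0$, then Hirzebruch proportionality determines the volume of a fake $X_u$. The finiteness theorem of Borel-Prasad \cite{BP} then bounds the dimension of the irreducible arithmetic examples. If $\chi(X_u)=0$, the Betti numbers give no such control of the volume.

We study the Grassmannian of oriented $q$-planes
$$
X_u=SO(p+q)/(SO(p)\times SO(q)),\qquad X=O(p,q)/(O(p)\times O(q)).
$$
Its Euler characteristic is zero exactly when $p$ and $q$ are odd. Our result is the following.

\begin{thm}\label{ThmMain} (see Theorem \ref{ThmCoh} and Corollary \ref{CorFake})
For each positive multiple $k$ of $16$, there is a number $N(k)$ with the following properties. Let $p\ge q\ge 3$ be odd.

(1) If $p+q\ge N(k)$, then every cocompact lattice $\Gamma\subset O(p,q)$ preserves a non-zero harmonic form of degree $kq$ on $X$ which is orthogonal to the invariant forms.

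(2) If $p+q\ge N(16)$, then there is no fake $SO(p+q)/(SO(p)\times SO(q))$.
\end{thm}

In (1), the lattice may be maximal and may have torsion, and $q$ may be as large as $p$. The number $N(k)$ is effective but very large. Table 1 shows the resulting picture. We do not decide its last two lines.

\begin{table}[h]
\centering
\begin{tabular}{ccc}
\toprule
$X_u$ & $\chi(X_u)$ & Fake $X_u$ \\
\midrule
Spaces of equal rank & $\neq 0$ & None, by \cite{BP} \\
Real Grassmannians, $p$ and $q$ odd & $0$ & None, by Theorem \ref{ThmMain} \\
$SU(n)/SO(n)$, $SU(2n)/Sp(n)$ & $0$ & Not treated \\
Compact simple Lie groups & $0$ & Not treated \\
\bottomrule
\end{tabular}
\caption{Irreducible spaces of rank at least $2$ and large dimension}
\end{table}

Non-invariant classes for orthogonal groups have been constructed by geodesic cycles (Millson-Raghunathan \cite{MR}), by theta series (Kudla-Millson \cite{KM}, Li \cite{Li}) and by Lefschetz numbers (Rohlfs-Speh \cite{RS}). The resulting non-vanishing theorems concern a sufficiently deep subgroup of finite index. They cannot exclude a fake space, because its cohomology may grow in a cover.

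We follow a strategy of Bergeron \cite{B} and Bergeron-Clozel \cite{BC} for congruence towers of hyperbolic manifolds. A geodesic cycle which stays far from its translates gives an almost harmonic form, and a spectral gap turns it into a harmonic form. The new point is that a large dimension can replace a deep level, uniformly in the field, the lattice and the signature.

In Section 1, we attach to $\Gamma$ a self-dual norm at every finite prime. In Section 2, we find a positive $k$-plane which has bounded denominators for these norms and whose orientation cannot be reversed by $\Gamma$. In Section 3, we show that its translates are sparse. In Section 4, we study the associated Poincar\'e series and obtain the spectral gap from theta series. The endoscopic classification of automorphic representations is not needed. Section 5 completes the proof.

\section{Arithmetic lattices and self-dual norms}

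Here we describe the arithmetic data of $\Gamma$. Throughout, $k$ is a fixed positive multiple of $16$, and $m=p+q\ge 20k$. The constants $c_1,c_2,\dots$ depend only on $k$.

\subsection{Rational structure}

Let $V_0=V_+\oplus V_-$ be the real quadratic space of signature $(p,q)$, with the bilinear form $(\ ,\ )$ and the standard basis $\varepsilon_1,\dots,\varepsilon_m$. Put $G=O(V_0)$, $K=O(V_+)\times O(V_-)$ and $X=G/K$. Write ${\rm Lie}(G)=\mathfrak{k}\oplus\mathfrak{s}$ for the Cartan decomposition. The metric of $X$ is normalized so that the matrices $X_{ij}=E_{i,p+j}+E_{p+j,i}$ form an orthonormal basis of $\mathfrak{s}$.

Let $\Gamma\subset G$ be a cocompact lattice. Margulis's arithmeticity theorem and the classification of groups of type $D$ (see \cite{WM} Chapters 5 and 18) give the following data.
\begin{itemize}
\item A totally real field $F$ of degree $d$, with a distinguished real place $\sigma_0$.
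\item An algebra $D$, which is either $F$ or a quaternion division algebra over $F$ split at all real places. We put $\delta=1$ or $2$ accordingly.
\item A right $D$-vector space $V$ of dimension $m/\delta$ with a non-degenerate form $\langle\ ,\ \rangle$, which is symmetric if $\delta=1$ and skew-Hermitian if $\delta=2$.
\end{itemize}
Let $A={\rm End}_D(V)$, with the adjoint involution $*$ and the reduced trace $\tr$. At a real place $\sigma$, the algebra with involution $A\otimes_\sigma\R$ is that of an $m$-dimensional quadratic space $V_\sigma$. We have $V_{\sigma_0}=V_0$, and we can take the other $V_\sigma$ to be positive definite. The group $\Gamma$ is commensurable with the group of isometries in an order of $A$.

We have $d\ge2$. Indeed, if $F=\mathbb{Q}$, then $V$ is isotropic by the Hasse principle, and $\Gamma$ is not cocompact.

Conjugation by $\gamma\in\Gamma$ preserves $A$, since $A$ is the $F$-span of every sufficiently small subgroup of finite index in $\Gamma$. By the Skolem-Noether theorem,
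\begin{align}\label{simil}
\gamma=a/\sqrt{\mu},\qquad a\in A,\qquad a^*a=\mu\in F,
\end{align}
where $\mu$ is totally positive.

\subsection{Invariant norms}

Let $\pp$ be a finite prime of $F$. By Morita equivalence, $(A\otimes F_\pp,*)$ is the endomorphism algebra of a space $V_\pp$, which is either quadratic over $F_\pp$ or skew-Hermitian over the quaternion division algebra. If $D=F$, we take $V_\pp=V\otimes F_\pp$.

For an ultrametric norm $\alpha$ on $V_\pp$, the dual norm is
$$\alpha^\vee(x)=\sup_{y\ne0}|\langle x,y\rangle|_\pp/\alpha(y).$$
We call $\alpha$ self-dual if $\alpha^\vee=\alpha$.

\begin{lem}\label{LemNorm}
There are self-dual norms $\alpha_\pp$ such that, for all $\gamma\in\Gamma$ written as in (\ref{simil}),
\begin{align}\label{inv}
\alpha_\pp(ax)=|\mu|_\pp^{1/2}\alpha_\pp(x)\qquad(x\in V_\pp).
\end{align}
For almost all $\pp$, the unit ball of the operator norm $\|\cdot\|_\pp$ of $\alpha_\pp$ is the completion of a fixed order of $A$.
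\end{lem}

\begin{proof}
Fix an order of $A$ and finitely many generators of $\Gamma$. For almost all $\pp$, the completed order is the endomorphism ring of a unimodular lattice, and the elements $a$ of the generators are units in it. For these primes, take the norm of that lattice.

For any other $\pp$, the norms on $V_\pp$ form the extended building of $GL(V_\pp)$, which is a complete CAT(0) space \cite{BT}. The group $\Gamma$ acts isometrically by $\alpha\mapsto|\mu|_\pp^{1/2}\alpha\circ a^{-1}$. Its orbits are bounded, because a subgroup of finite index lies in an order. Duality is an isometric involution commuting with this action. The Bruhat-Tits fixed point theorem gives a common fixed point.
\end{proof}

The elements of $G$ satisfying (\ref{simil}) and (\ref{inv}) for all $\pp$ form a group. It is discrete, since it normalizes the order $\{x\in A\mid \|x\|_\pp\le1\text{ for all }\pp\}$. It suffices to prove Theorem \ref{ThmMain} (1) for this larger lattice, so \emph{from now on $\Gamma$ denotes this group}.

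Let $\mathbf{G}={\rm Spin}(V)$, let $K_\pp\subset\mathbf{G}(F_\pp)$ be the stabilizer of $\alpha_\pp$, and put $K_f=\prod_\pp K_\pp$. The image $\Gamma_1$ of $\mathbf{G}(F)\cap K_f$ in $G$ is a subgroup of finite index in $\Gamma$.

\begin{lem}\label{LemSplit}
The space $V_\pp$ contains $k$ mutually orthogonal hyperbolic planes whose orthogonal projections have operator norm at most $1$. The $i$-th plane has a basis $v_i,v_i'$ with
$$\langle v_i,v_i\rangle=0,\qquad\langle v_i,v_i'\rangle=1,\qquad\alpha_\pp(v_i)\alpha_\pp(v_i')=1.$$
\end{lem}

\begin{proof}
Write $\alpha=\alpha_\pp$. Since the dimension is at least $5$, there is an isotropic vector $v$. By self-duality, there is $v'$ with $\langle v,v'\rangle=1$ and $\alpha(v)\alpha(v')=1$. The projection of $x$ to their span is $vb+v'b'$, where
$$b'=\langle v,x\rangle,\qquad b=\pm(\langle v',x\rangle-\langle v',v'\rangle b').$$
We have $|b'|_\pp\le\alpha(v)\alpha(x)$ and $|b|_\pp\le\alpha(v')\alpha(x)$. So the projection has norm at most $1$. It follows that $\alpha$ is self-dual on the orthogonal complement, and we can repeat the argument there.
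\end{proof}

\section{A positive plane with an invariant orientation}

This section produces the geodesic cycle on which the construction rests.

\subsection{Embeddings of a definite space}

Choose a $D$-line $W_0\subset V$ which is positive definite at $\sigma_0$. If $D=F$, rescale the form by a totally positive number so that $W_0$ has a vector of square $1$. Put $n=k/\delta$, and let $W$ be the orthogonal sum of $n$ copies of $W_0$. A sum of eight squares is hyperbolic over every $\pp$-adic field. Hence $W$ is hyperbolic at every finite prime.

Let $Y\subset{\rm Hom}_D(W,V)=V^n$ be the variety of isometric embeddings. It is homogeneous under $\mathbf{G}$. The stabilizer $\mathbf{H}$ of a point is the spin group of the orthogonal complement. So $\mathbf{H}$ is simply connected and is non-compact at $\sigma_0$. Let $\A$ and $\A_f$ be the adeles and the finite adeles of $F$.

\begin{lem}\label{LemY}
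(1) There exists $\iota_0\in Y(F)$.

(2) Let $\iota_\pp\in Y(F_\pp)$ be given, with $\iota_\pp=\iota_0$ for almost all $\pp$. Then some $\iota\in Y(F)$ lies in $K_\pp\iota_\pp$ for all $\pp$.

(3) For $\iota\in Y(F)$, there is a $K_f$-stable compact open set $\mathcal{U}\subset V^n(\A_f)$ such that $Y(F)\cap\mathcal{U}=\Gamma_1\iota$.
\end{lem}

\begin{proof}
(1) Suppose that fewer than $n$ copies of $W_0$ have been embedded, with orthogonal complement $V'$. Then $V'\oplus(-W_0)$ is isotropic at every place. So it is isotropic over $F$ (\cite{S} Chapters 6 and 10). As $V'$ is anisotropic, it contains another copy of $W_0$.

(2) We have $H^1(F_\pp,\mathbf{H})=1$, so $\mathbf{G}(F_\pp)$ is transitive on $Y(F_\pp)$. Now apply strong approximation to $\mathbf{G}$ (see \cite{PR} Theorems 6.4 and 7.12).

(3) At each real place, $Y(\R)$ is connected, and so it is a single orbit. The Hasse principle for $H^1(F,\mathbf{H})$ (\cite{PR} Theorem 6.6) shows that $\mathbf{G}(F)$ is transitive on $Y(F)$. Strong approximation for the stabilizer $\mathbf{H}$ of $\iota$ gives
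$$\mathbf{H}(\A_f)=(K_f\cap\mathbf{H}(\A_f))\,\mathbf{H}(F).$$
These two facts imply $Y(F)\cap K_f\iota=\Gamma_1\iota$. Since $\mathbf{H}$ is connected, $K_f\iota$ is compact and open in $Y(\A_f)$. It is therefore cut out by a compact open subset of $V^n(\A_f)$, which we replace by the union of its $K_f$-translates.
\end{proof}

\subsection{Denominators and orientation}

An embedding $\iota\in Y(F)$ determines an orthogonal projection $e\in A$ and a positive definite $k$-plane $P=eV_0$. Let $\Gamma_P$ be the stabilizer of $P$ in $\Gamma$.

\begin{prop}\label{PropPlane}
We can choose $\iota$ so that
\begin{itemize}
\item[(i)] $\|3^{18}e\|_\pp\le1$ for every $\pp$,
\item[(ii)] every element of $\Gamma_P$ preserves the orientation of $P$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{The case $\delta=2$.} Since $W$ is locally hyperbolic, Lemma \ref{LemSplit} gives local embeddings whose projections have norm at most $1$. For almost all $\pp$, the embedding $\iota_0$ has this property. So (i) follows from Lemma \ref{LemY} (2).

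If $a/\sqrt\mu\in\Gamma_P$, then $a$ induces a similitude of $W$ of reduced norm $\pm\mu^{k/2}$. By Dieudonn\'e's theorem (\cite{KMRT} Theorem 13.38), the minus sign would imply $D\simeq({\rm disc}\,W,\mu)_F$. But ${\rm disc}\,W$ is a square and $D$ is a division algebra. This proves (ii).

\emph{The case $\delta=1$.} Put $r=k/2$. Let $u_1,\dots,u_k$ be an orthonormal basis of $W$. Write $W=W_1\oplus W_2$, where $W_1$ is spanned by the first $r$ vectors and $W_2$ by the others. Both summands are locally hyperbolic. For $\pp\nmid3$, choose $\iota_\pp$ so that the projections $e_1,e_2$ to the images of $W_1,W_2$ have norm at most $1$. Again $\iota_0$ serves for almost all $\pp$.

For $\pp\mid3$, we use another basis of $W$:
$$b_i=27u_i,\qquad b_{r+i}=u_i+243u_{r+i}\qquad(1\le i\le r).$$
Its Gram matrix $T$ and the matrix $3^{16}T^{-1}$ have entries in $\mathbb{Z}$. In Lemma \ref{LemSplit}, replace $v_i'$ by $v_i'-\frac12\langle v_i',v_i'\rangle v_i$, so that it becomes isotropic. Rescale the pair so that $1\le\alpha_\pp(v_i)\le|3|_\pp^{-1}$. Then
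$$\iota_\pp(b_i)=v_i+\frac12\sum_jT_{ij}v_j'$$
is an isometric embedding, and
\begin{align}\label{approx}
\max_i|t_i|_\pp\le\alpha_\pp\Big(\sum_it_i\iota_\pp(b_i)\Big)\le|3|_\pp^{-1}\max_i|t_i|_\pp .
\end{align}
The first inequality is seen by pairing with $v_i'$. The projection to the image is
$$x\mapsto\sum_{i,j}(T^{-1})_{ij}\langle\iota_\pp(b_j),x\rangle\,\iota_\pp(b_i),$$
which has norm at most $|3|_\pp^{-18}$. Lemma \ref{LemY} (2) gives a global $\iota$ with all of these norm estimates. In particular, (i) holds.

Let $a/\sqrt\mu\in\Gamma_P$. Write its action on $W$ in the basis $(u_i)$ as an orthogonal matrix $g$ over $F(\sqrt\mu)$, with blocks $g_{ij}$ of size $r$. By (\ref{inv}) and (\ref{approx}), its matrix $g'$ in the basis $(b_i)$ has the property that $3g'$ is integral at all primes above $3$.

The lower left block of $g'$ is $g_{21}/9$. So $g_{21}/3$ is integral above $3$. At $\pp\nmid3$, the matrix ${}^tg_{21}g_{21}$ represents $\mu^{-1}e_1a^*e_2ae_1$, which has norm at most $1$. Therefore the eigenvalues of $\frac19{}^tg_{21}g_{21}$ are algebraic integers. All of their conjugates lie in $[0,\frac19]$, because $g$ is a real orthogonal matrix at every infinite place. Hence they vanish and $g_{21}=0$. By orthogonality, $g_{12}=0$ also.

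Now the diagonal blocks of $g'$ are $g_{11}$ and $g_{22}$, and its upper right block is $(g_{11}-g_{22})/27$. Thus $3g_{22}$ and $(g_{11}-g_{22})/9$ are integral above $3$. It follows that
$${}^tg_{22}g_{11}=1+{}^tg_{22}(g_{11}-g_{22})\equiv1\pmod 3 .$$
The determinant of this matrix is $\det g=\pm1$. So $\det g=1$.
\end{proof}

We fix such an $\iota$ and an orientation of $P$. Let $\mathcal{P}=\Gamma P$. By (ii), every plane in $\mathcal{P}$ has a well-defined orientation. By (\ref{inv}), the projection $e_Q$ to any $Q\in\mathcal{P}$ satisfies (i).

\section{Distribution of the translates}

We show that most points of the cycle defined by $P$ are far from all of its other translates.

\subsection{A distance function}

For $x=(x_1,\dots,x_k)\in V_0^k$, let $S(x)$ be the Gram matrix of the $V_+$-components and put $J(x)=\det S(x)$. Let $y$ be the $q\times k$ matrix of the $V_-$-components. If $x$ is orthonormal, then $S(x)=1+{}^tyy$.

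For a positive $k$-plane $Q$ with an orthonormal basis $x$, define
$$\ell_Q(gK)=\log J(g^{-1}x)\ge0 .$$
Its zero set $X_Q\subset X$ is the symmetric space of $O(Q^\perp)$. By the singular value decomposition, up to $K\times O(k)$ an orthonormal frame has the form
\begin{align}\label{normal}
x_j=\cosh (r_j)\,\varepsilon_j+\sinh (r_j)\,\varepsilon_{p+j},\qquad r_j\ge0,
\end{align}
where $r_j=0$ for $j>q$. At this frame, $\log J=2\sum_j\log\cosh r_j$. The derivative of $\log J$ along $X_{ij}$ is $2\tanh r_j$ if $i=j\le k$, and is zero otherwise. Consequently,
\begin{align}\label{Lip}
|\nabla\ell_Q|\le2\sqrt k,\qquad {\rm dist}(z,X_Q)\le\tfrac12\ell_Q(z)+k .
\end{align}

\subsection{Counting the translates}

The next proof uses the polynomial method modulo a prime, in the manner of Frankl-Wilson \cite{FW}. Regev and Stephens-Davidowitz \cite{RSD} count short vectors of integral lattices by a related argument.

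\begin{lem}\label{LemCount}
For $R>0$, there is a constant $c(k,R)$ such that, for every $z\in X$,
$$\#\{Q\in\mathcal{P}\mid\ell_Q(z)\le Rd\}\le m^{c(k,R)d}.$$
\end{lem}

\begin{proof}
Let $\mathcal{S}$ be this set. For $Q,Q'\in\mathcal{S}$, put
$$t(Q,Q')=3^{36}\big(k-\tr(e_Qe_{Q'})\big).$$
It lies in $\mathcal{O}_F$ by Proposition \ref{PropPlane} (i).

At a place $\sigma\ne\sigma_0$, the number $k-\tr(e_Qe_{Q'})=\frac12\tr\big((e_Q-e_{Q'})^2\big)$ lies in $[0,k]$, and it is zero only for $Q=Q'$. At $\sigma_0$, take orthonormal bases $x,x'$ of $Q,Q'$. For the Euclidean structure defined by $z$, each basis vector has squared length at most $2e^{Rd}$. So
$$0\le\tr(e_Qe_{Q'})=\sum_{i,j}(x_i,x_j')^2\le4k^2e^{2Rd}.$$
Choose a prime number $l>4\cdot3^{36}k^2e^{2R}$. For $Q\ne Q'$, we obtain $0<|N_{F/\mathbb{Q}}\,t(Q,Q')|<l^d$. Hence $t(Q,Q')\notin l\mathcal{O}_F$.

Let $L$ be the $\mathbb{Z}$-span of the $e_Q$ for $Q\in\mathcal{S}$. It lies in $3^{-18}$ times an order, so it is free of rank at most $m^2d$. Let $\xi_1,\dots,\xi_d$ be $\mathbb{F}_l$-coordinates on $\mathcal{O}_F/l\mathcal{O}_F$. The function
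$$f_Q(u)=\prod_{i=1}^d\Big(1-\xi_i\big(3^{36}(k-\tr(e_Qu))\big)^{l-1}\Big)$$
is a polynomial of degree at most $ld$ on $L/lL$. It has the value $1$ at $e_Q$ and the value $0$ at every other $e_{Q'}$. So the $f_Q$ are linearly independent, and
$$\#\mathcal{S}\le\binom{m^2d+ld}{ld}\le(3m^2)^{ld}.\qedhere$$
\end{proof}

\subsection{Points close to another translate}

The quotient $\Gamma_P\backslash X_P$ is compact, because $V$ is anisotropic. Volumes of quotients are taken in the orbifold sense.

\begin{prop}\label{PropRare}
For $R>0$, let $\mathcal{B}_R$ be the set of $z\in X_P$ such that $\ell_Q(z)\le Rd$ for some $Q\in\mathcal{P}-\{P\}$. Then
$$\frac{{\rm vol}(\Gamma_P\backslash\mathcal{B}_R)}{{\rm vol}(\Gamma_P\backslash X_P)}\le e^{-(m-3k)d}\,m^{c(k,R+4k)d}.$$
\end{prop}

\begin{proof}
Fix $Q\neq P$ and set $u=(1-e)e_Q(1-e)\in A$. Its trace $k-\tr(ee_Q)$ is not zero. It is self-adjoint, and it is semisimple, as one sees at a definite place. Therefore $U=uV_0$ is a non-degenerate subspace of $P^\perp$ with $1\le\dim U\le k$.

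Let $\tau$ be the involution of $P^\perp$ which is $-1$ on $U$ and $1$ on the orthogonal complement. Its fixed set $Z$ in $X_P$ is a non-empty proper totally geodesic submanifold, stable under $\Gamma_P\cap\Gamma_Q$. Let $\Phi$ move each point of $X_P-Z$ away from $Z$, by the distance $t=2\sqrt k\,d$, along the geodesic normal to $Z$. This map is injective and commutes with $\Gamma_P\cap\Gamma_Q$.

We estimate its Jacobian. A unit normal vector $\nu$ of $Z$ acts on $P^\perp$ as an operator anticommuting with $\tau$. So its rank is at most $2k$. Its non-zero eigenvalues are $\pm\lambda_j$ with $\sum\lambda_j^2=1$, and the largest one satisfies $\lambda_1\ge1/\sqrt k$. Its kernel has dimension at least $m-3k$. Hence the Jacobi operator $({\rm ad}\,\nu)^2$ has the eigenvalue $\lambda_1^2$ with multiplicity at least $m-3k$.

This operator commutes with $\tau$, so it preserves the tangent and normal spaces of $Z$. The volume density at distance $\rho$ from $Z$ is therefore a product of factors $\cosh\lambda\rho$ and $\lambda^{-1}\sinh\lambda\rho$, where $\lambda^2$ is an eigenvalue. When $\rho$ increases by $t$, each factor is multiplied by at least $\cosh\lambda t$. So the Jacobian of $\Phi$ is at least
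$$(\cosh 2d)^{m-3k}\ge e^{(m-3k)d}.$$

Let $v_Q(R)$ be the volume of $(\Gamma_P\cap\Gamma_Q)\backslash\{z\in X_P\mid\ell_Q(z)\le Rd\}$. By (\ref{Lip}), $\Phi$ increases $\ell_Q$ by at most $4kd$. Thus
$$v_Q(R)\le e^{-(m-3k)d}v_Q(R+4k).$$
Sum this over the $\Gamma_P$-orbits in $\mathcal{P}-\{P\}$. The sum of the $v_Q(R)$ is at least ${\rm vol}(\Gamma_P\backslash\mathcal{B}_R)$. By unfolding and Lemma \ref{LemCount}, the sum of the $v_Q(R+4k)$ is at most $m^{c(k,R+4k)d}\,{\rm vol}(\Gamma_P\backslash X_P)$.
\end{proof}

\section{Poincar\'e series and theta series}

Let $C$ be the Casimir operator of $G$, normalized so that its $\mathfrak{s}$-part is $\sum X_{ij}^2$. We construct a function on $\Gamma\backslash G$ which is almost annihilated by $C$, and then study its spectral decomposition.

\subsection{A square integrable function}

Put $w_j=\varepsilon_{2j-1}+\sqrt{-1}\,\varepsilon_{2j}$ for $1\le j\le k$. On the open subset $\{J\ne0\}$ of $V_0^k$, define
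$$h(x)=\det\big((x_i,w_j)\big),\qquad\psi=h^qJ^{-s},\qquad s=\frac{p+2q-k-1}{2}.$$
This is an instance of the functions of Flensted-Jensen \cite{FJ}, but we check directly what we need. On orthonormal frames, $\psi$ depends only on the oriented plane. So we can put $\psi_Q(g)=\psi(g^{-1}Q)$ for $Q\in\mathcal{P}$.

Set $R_0=2k+8$. Fix a smooth function $\chi:\R\rightarrow[0,1]$ which is $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put
$$\tilde\psi_Q=\chi(\ell_Q-R_0d)\,\psi_Q .$$

\begin{lem}\label{LemPsi}
(1) $C\psi_Q=0$.

(2) $C\tilde\psi_Q$ is supported in $\{R_0d\le\ell_Q\le R_0d+1\}$, and $|C\tilde\psi_Q|\le c_1m^2|\psi_Q|$.

(3) The integral $I=\int_{\Gamma_P\backslash G}|\psi_P|^2$ is finite and positive. The region $\{\ell_P\ge R_0d\}$ contributes at most $e^{-md}I$.
\end{lem}

\begin{proof}
(1) Let $\square_{ij}=(\partial/\partial x_i,\partial/\partial x_j)$. If $f(xa)=\det(a)^\nu f(x)$ for $a\in GL_k^+(\R)$, then expanding the Casimir operator gives
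$$Cf=k\nu(\nu+m-k-1)f-\sum_{i,j}(x_i,x_j)\square_{ij}f .$$
For $\psi$, we have $\nu=q-2s=-(m-k-1)$, so the first term is zero. The $w_j$ span an isotropic space, so $\square_{ij}h^q=0$. Differentiation then gives
$$\square_{ij}(h^qJ^b)=2b(2b+p+2q-k-1)(S^{-1})_{ij}\,h^qJ^b,$$
which vanishes for $b=-s$.

(2) Write $\chi_Q=\chi(\ell_Q-R_0d)$. This function is right $K$-invariant, so
$$C\tilde\psi_Q=\psi_Q\sum X_{ij}^2\chi_Q+2\sum(X_{ij}\chi_Q)(X_{ij}\psi_Q).$$
The number $J$ is the squared length of the $\bigwedge^kV_+$-component of $x_1\wedge\dots\wedge x_k$. For an orthonormal frame, the whole vector has squared Euclidean length $\det(1+2\,{}^tyy)\le2^kJ$. Hence $X_{ij}\ell_Q$ and $X_{ij}^2\ell_Q$ are bounded in terms of $k$. This bounds the first sum, which has $pq\le m^2$ terms.

The quotient $h/J^{1/2}$ depends only on the oriented span of the $V_+$-components. By the computation at (\ref{normal}), its derivative along the gradient of $\log J$ is zero. So
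$$\sum(X_{ij}\ell_Q)(X_{ij}\psi_Q)=-\tfrac12(m-k-1)|\nabla\ell_Q|^2\psi_Q,$$
and (\ref{Lip}) bounds the second sum.

(3) As $\Gamma_P$ is cocompact in the stabilizer of $P$, we may integrate over the manifold of orthonormal frames. Its invariant measure is $J^{(p-k-1)/2}dy$ times the invariant probability measure on the $O(V_+)$-orbit over $y$. The mean of $|h|^{2q}$ on this orbit is a positive constant times $J^q$. So the measure $|\psi|^2$ projects to a multiple of $\det(1+{}^tyy)^{-s}dy$.

We use the matrix beta integral
$$\mathcal{I}(b)=\int\det(1+{}^tyy)^{-b}dy=\pi^{qk/2}\prod_{j=0}^{k-1}\frac{\Gamma(b-\frac{q+j}2)}{\Gamma(b-\frac j2)}\qquad\Big(b>\frac{q+k-1}2\Big),$$
where $\Gamma(\cdot)$ is the gamma function. For $s-\frac m8\le b\le s$, all of its arguments lie in $[\frac m4+1,m]$. There the logarithmic derivative of the gamma function lies between $\log\frac m4$ and $\log m$. Hence $\mathcal{I}(s-\frac m8)\le4^{km/8}\mathcal{I}(s)$. By Markov's inequality, the region in question has relative mass at most $e^{-R_0dm/8}4^{km/8}\le e^{-md}$.
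\end{proof}

\subsection{The Poincar\'e series}

Define the locally finite sum
$$\Omega=\sum_{Q\in\mathcal{P}}\tilde\psi_Q\ \in C^\infty(\Gamma\backslash G).$$
Since $q$ is odd, $\psi$ changes its sign with the orientation. So Proposition \ref{PropPlane} (ii) is essential for the $\Gamma$-invariance of this sum.

\begin{prop}\label{PropAlmost}
There is a number $N(k)$ such that the $L^2$-norms satisfy $\|C\Omega\|<\|\Omega\|$ whenever $m\ge N(k)$.
\end{prop}

\begin{proof}
By Lemma \ref{LemCount}, each point lies in the support of at most $m^{c_2d}$ terms. The Cauchy-Schwarz inequality and Lemma \ref{LemPsi} give
\begin{align}\label{upper}
\|C\Omega\|^2\le m^{c_2d}\,c_1^2m^4\,e^{-md}I .
\end{align}

For $g\in G$, let $z(g)$ be the point of $X_P$ nearest to $gK$. By (\ref{Lip}), there is $R_1$, depending only on $k$, with the following property. If $\ell_P(gK)\le R_0d$ and $\ell_Q(gK)\le R_0d+1$, then $\ell_Q(z(g))\le R_1d$. Consider the set
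$$\{g\in G\mid\ell_P(gK)\le R_0d,\ z(g)\notin\mathcal{B}_{R_1}\}.$$
On this set we have $\Omega=\psi_P$, and its quotient by $\Gamma_P$ injects into $\Gamma\backslash G$.

The measure $|\psi_P|^2dg$ is invariant under the stabilizer of $P$ in $G$. So its image under $g\mapsto z(g)$ is a multiple of the volume of $X_P$. Lemma \ref{LemPsi} (3) and Proposition \ref{PropRare} now give
\begin{align}\label{lower}
\|\Omega\|^2\ge\big(1-e^{-md}-e^{-(m-3k)d}m^{c_3d}\big)I .
\end{align}
If $m$ is large in terms of $k$, then for every $d$ the right hand side of (\ref{upper}) is less than $I/2$, and that of (\ref{lower}) is greater than $I/2$.
\end{proof}

\subsection{The spectral gap}

We need a gap only for those eigenfunctions which occur in $\Omega$. We shall lift them to cusp forms of weight $\kappa=m/2$ on a symplectic group. The principle that Fourier coefficients of theta lifts are periods is taken from \cite{KM}.

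\begin{prop}\label{PropGap}
Let $\eta\in C^\infty(\Gamma\backslash G)$ satisfy $C\eta=-\lambda\eta$ with $\lambda\in\R$. If $\eta$ is not orthogonal to $\Omega$, then $\lambda=0$ or $\lambda\ge2(m-2k-2)$.
\end{prop}

\begin{proof}
Let $\mathbf{G}'$ be the isometry group of the hyperbolic space $D^{2n}$, which we take to be alternating if $\delta=1$ and Hermitian if $\delta=2$. It forms a dual pair with the isometry group of $V$. Since $m$ is even, the Weil representation $\omega$ on the Schwartz space of $V^n(\A)$ is a representation of $\mathbf{G}'(\A)$ (see \cite{W}, \cite{Ku}).

At each real place, identify $\mathbf{G}'$ with $Sp_{2k}(\R)$ and $V^n\otimes_\sigma\R$ with $V_\sigma^k$, in such a way that $Y$ becomes the set of orthonormal frames. We arrange that $\iota$ is positively oriented at $\sigma_0$. Define a Schwartz function $\varphi$ by its local factors. At $\sigma_0$, take
$$\varphi_0(x)=h(x)^q\exp\big(-\pi\tr(S(x)+{}^tyy)\big).$$
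At the other real places, take the Gaussian. At the finite places, take the characteristic function of the set $\mathcal{U}$ of Lemma \ref{LemY} (3). Since $h^q$ is pluriharmonic, the group $U(k)\subset Sp_{2k}(\R)$ acts on $\varphi_0$ by $\det^{q+(p-q)/2}=\det^\kappa$. Put
$$\theta(g',g)=\sum_{x\in V^n}(\omega(g')\varphi)(g^{-1}x),\qquad f(g')=\int_{\Gamma_1\backslash G}\theta(g',g)\overline{\eta(g)}\,dg,$$
where $g\in G$ acts at $\sigma_0$ only. The domain of integration is compact. So $f$ is a smooth function of uniform moderate growth on $\mathbf{G}'(F)\backslash\mathbf{G}'(\A)$.

\emph{Step 1: $f$ is cuspidal.} The function $\varphi_0$ vanishes on linearly dependent tuples. By the Iwasawa decomposition, so does each of its translates under $Sp_{2k}(\R)$. Thus only $D$-independent $x$ contribute to $\theta$. Their Gram matrices are non-degenerate, because $V$ is anisotropic. So the Fourier expansion of $f$ along the Siegel parabolic subgroup has only non-degenerate terms, and all constant terms of $f$ vanish. It follows that $f$ and its derivatives are rapidly decreasing (\cite{MW} Section I.2). In particular, they are square integrable.

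\emph{Step 2: $f\ne0$.} Define a complex Radon measure $\beta$ on the positive semi-definite $k\times k$ matrices by
$$\beta(\phi)=\int_{\Gamma_1\backslash G}\overline{\eta(g)}\sum_{x\in\Gamma_1\iota}h(g^{-1}x)^q\,\phi\big(S(g^{-1}x)-1\big)\,dg .$$
Unfolding shows that it has polynomial growth.

Take $\phi(B)=\chi(\log\det(1+B)-R_0d)\det(1+B)^{-s}$. A plane is spanned by only finitely many frames in $\Gamma_1\iota$, since $W$ is totally definite. All of these frames are positively oriented. So the average over $\Gamma_1\backslash\Gamma$ of the inner sum is a positive multiple of $\Omega$. By hypothesis, $\beta(\phi)\neq0$.

Now take the Fourier coefficient of $f$ indexed by the Gram matrix of $W$. It is given by the terms with $x\in Y(F)\cap\mathcal{U}=\Gamma_1\iota$. At the element $a\in GL_k^+(\R)$ of the Levi subgroup at $\sigma_0$, its value is a non-zero factor times
$$\int\exp\big(-2\pi\tr(a\,{}^ta\,B)\big)\,d\beta(B).$$
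The Laplace transform is injective, so this is not identically zero.

\emph{Step 3: the eigenvalue.} For a highest weight $\nu=(\nu_1,\dots,\nu_k)$ of $U(k)$, put
$$\mathsf{c}(\nu)=\sum_{i=1}^k\big((\nu_i-i)^2-i^2\big).$$
On a vector of $U(k)$-type $\nu$, the Casimir operator of $Sp_{2k}(\R)$ is
$$C'=\mathsf{c}(\nu)+2\sum_\alpha E_\alpha E_{-\alpha}.$$
Here $\alpha$ runs over the non-compact positive roots, and $E_\alpha^*=-E_{-\alpha}$ in a unitary representation. So a smooth vector $v$ of type $\nu$ satisfies
\begin{align}\label{Bochner}
(C'v,v)_{L^2}=\mathsf{c}(\nu)\|v\|^2-2\sum_\alpha\|E_{-\alpha}v\|^2 .
\end{align}
On the Schwartz space of $V_0^k$, the two Casimir operators are related by $C'=C+\mathsf{c}(\kappa,\dots,\kappa)$ (see \cite{H}, \cite{P}). Hence, at $\sigma_0$,
$$C'f=(\mathsf{c}(\kappa,\dots,\kappa)-\lambda)f .$$
Suppose that $\lambda\neq0$. By (\ref{Bochner}), some $v=E_{-\alpha}f$ is not zero. It has the same eigenvalue as $f$, and its type is $(\kappa,\dots,\kappa,\kappa-2)$. Applying (\ref{Bochner}) to $v$, we obtain
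$$\lambda\ge(\kappa-k)^2-(\kappa-k-2)^2=2(m-2k-2).\qedhere$$
\end{proof}

\section{Cohomology of $\Gamma$ and fake Grassmannians}

It remains to turn $\Omega$ into a differential form.

\begin{thm}\label{ThmCoh}
Let $p\ge q\ge3$ be odd with $p+q\ge N(k)$. Every cocompact lattice in $O(p,q)$ preserves a non-zero harmonic $kq$-form on $X$ which is pointwise orthogonal to the forms invariant under the identity component of $O(p,q)$.
\end{thm}

\begin{proof}
The polynomial $h^q$ is a highest weight vector for $SO(p)$, of weight $(q,\dots,q,0,\dots,0)$ with $k$ non-zero entries. It is fixed by $O(p-2k)\times O(q)$. So it generates an irreducible $K$-module $\mathcal{E}$. The vector
$$\bigwedge_{i=1}^k\bigwedge_{j=1}^q(w_i\otimes\varepsilon_{p+j})\ \in\ \bigwedge\nolimits^{kq}(V_+\otimes V_-)_\mathbb{C}=\bigwedge\nolimits^{kq}\mathfrak{s}_\mathbb{C}$$
has the same properties, since $O(q)$ acts on it by $\det^k=1$. Hence $\mathcal{E}$ is a direct summand of $\bigwedge^{kq}\mathfrak{s}_\mathbb{C}$.

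Since $J$ is $K$-invariant, $\Omega$ lies in the $\mathcal{E}$-isotypic part of $L^2(\Gamma\backslash G)$. On this part, $C$ is a self-adjoint elliptic operator over the compact orbifold $\Gamma\backslash X$. So there is an orthonormal basis of smooth eigenfunctions. If $\Omega$ were orthogonal to the kernel of $C$, Proposition \ref{PropGap} would give
$$\|C\Omega\|\ge2(m-2k-2)\|\Omega\|.$$
This contradicts Proposition \ref{PropAlmost}.

Thus there is a non-zero $K$-homomorphism $\mathcal{E}\rightarrow C^\infty(\Gamma\backslash G)$ whose image is annihilated by $C$. Compose it with the projection $\bigwedge^{kq}\mathfrak{s}_\mathbb{C}\rightarrow\mathcal{E}$. The result is a $\Gamma$-invariant $kq$-form on $X$, which is harmonic by Kuga's lemma (\cite{BW} Chapter II). It is pointwise orthogonal to the invariant forms, because $\mathcal{E}$ has no non-zero $SO(p)$-fixed vector. Finally, it is preserved by the original lattice, which is a subgroup of $\Gamma$.
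\end{proof}

\begin{cor}\label{CorFake}
(1) If $p\ge q\ge3$ are odd and $p+q\ge N(16)$, there is no fake $SO(p+q)/(SO(p)\times SO(q))$.

(2) Let $X_u$ be irreducible, of rank at least $2$ and of sufficiently large dimension. If a fake $X_u$ exists, then $X_u$ is $SU(n)/SO(n)$, $SU(2n)/Sp(n)$ or a compact simple Lie group.
\end{cor}

\begin{proof}
(1) Apply Theorem \ref{ThmCoh} to the inverse image of the lattice in $O(p,q)$. By Hodge theory, the Betti number of the quotient in degree $16q$ exceeds that of $X_u$.

(2) The lattice is arithmetic by Margulis's theorem. Suppose that $\chi(X_u)\ne0$. By Hirzebruch proportionality, its covolume is $1$ for the Haar measure which gives volume $1$ to the compact real form. By \cite{BP} Theorem A, only finitely many simple groups of absolute rank at least $2$ have an arithmetic lattice whose covolume, in this normalization, is below a given bound. So $\chi(X_u)=0$ in large dimension. By Cartan's classification, $X_u$ is then one of the listed spaces or a Grassmannian with $p$ and $q$ odd. The latter is excluded by (1).
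\end{proof}

Two questions are left open.

\begin{itemize}
\item The prime $l$ in Lemma \ref{LemCount} makes $N(16)$ enormous. Our argument says nothing about small Grassmannians. In particular, it does not show that their fakes fall into finitely many commensurability classes.

\item The construction of Section 2 needs a form of large rank over $D$. Lattices in $SL_n(\R)$ and $SL_n(\mathbb{H})$ which come from division algebras of large degree need not have such a form. For complex groups, we have no substitute for the inequality of Section 4.3. These are the cases in the last two lines of Table 1.
\end{itemize}

\end{document}
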